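\documentclass{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\cov}{\operatorname{Cov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\musc}{\mu_{\mathrm{sc}}}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Large Deviations of Linear Eigenvalue Statistics]{Large Deviations of Linear Eigenvalue Statistics for Wigner and Sample Covariance Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

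\begin{abstract}
Let $M_n$ be an $n\times n$ Wigner or sample covariance matrix built from bounded i.i.d.\ entries, such as random signs. We compute
$$ \lim_{n\to\infty}\frac1{n^2}\log\E\exp\Big(n\sum_{i=1}^n f(\lambda_i(M_n))\Big) $$
for all $f$ in a fixed ball of a Sobolev space. This gives the exact large deviation rate, at speed $n^2$, for linear eigenvalue statistics in a fixed neighborhood of their limit, and for the spectral distribution of a Wigner matrix in a smooth neighborhood of the semicircle law. The rate is the logarithmic energy plus an explicit function of the second moment. For a class of log-concave entries, including uniform ones, we treat all concave Lipschitz $f$ with no smallness assumption. For random signs the smallness assumption cannot be removed.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the following two ensembles.

\subsection{Wigner Random Matrices}

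\begin{definition}[Wigner random matrix]
Let $P$ be a probability measure on $\R$ with mean zero and variance one. A real symmetric matrix $M_n=\frac1{\sqrt n}(w_{ij})_{1\le i,j\le n}$ is a Wigner matrix with entry law $P$ if the variables $w_{ij}$, $i<j$, are independent with law $P$.
\end{definition}

For a symmetric matrix $B$ we write $\lambda_i(B)$ for its eigenvalues and $\mu_B$ for their empirical distribution. The linear eigenvalue statistic of a test function $f$ is $L_n[f]:=\tr f(M_n)$. The partial linear statistic $S_{n,k}[f]$ is the same sum with $k$ uniformly chosen eigenvalues left out.

\begin{definition}[Conditions {\bf B0} and {\bf B1}]
Condition {\bf B0} holds with bound $K$ if all the $w_{ij}$, including the diagonal ones, lie in $[-K,K]$. Condition {\bf B1} holds with parameter $\kappa\ge0$ if, in addition, $P$ has a density on $[-K,K]$ proportional to $e^{-v(x^2)}$, where $v\in C^2[0,K^2]$ is convex and $v'\ge\kappa$.
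\end{definition}

\begin{remark}
Condition {\bf B0} covers random signs and the standardized adjacency matrix of the random graph $G(n,p)$ with $p$ fixed. The uniform law on $[-\sqrt3,\sqrt3]$ satisfies {\bf B1} with $\kappa=0$.
\end{remark}

\subsection{Sample Covariance Random Matrices}

\begin{definition}[Sample covariance matrix]
A sample covariance matrix with entry law $P$ is $A_n=\frac1nX_n^{\mathrm T}X_n$, where $X_n$ is an $n\times n$ matrix whose entries are independent with law $P$.
\end{definition}

\subsection{Known Results}

The law of large numbers for $L_n[f]$ is Wigner's theorem: $\mu_{M_n}$ converges to the semicircle law $\musc$ on $[-2,2]$. The central limit theorem is also well understood. Let $\mathcal H_s$ be the Sobolev space of real functions with
$$ \|f\|_s^2:=\int(1+2|t|)^{2s}|\hat f(t)|^2\,dt<\infty . $$
Shcherbina \cite{S} proved that $L_n[f]-\E L_n[f]$ is asymptotically normal, without normalization, when $s>3/2$. The regularity was later lowered in \cite{SW,LS}. O'Rourke and Soshnikov \cite{OS} found the limit laws of $S_{n,k}[f]$, and showed that omitting one eigenvalue already destroys normality. Behind these results is the rigidity of the spectrum; see \cite{BLZ} for sharp forms of it.

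The third classical question is that of large deviations. Because of rigidity, moving $\frac1nL_n[f]$ by a fixed amount has probability at most $e^{-cn^2}$ for bounded entries \cite{GZ}. For Gaussian entries the exact exponent was found by Ben Arous and Guionnet. Put
$$ \Sigma(\mu):=\iint\log|x-y|\,d\mu(x)d\mu(y),\qquad m_j(\mu):=\int x^j\,d\mu(x). $$

\begin{theorem}[Large deviations for the GOE; \cite{BG}]\label{thm:BG}
If $M_n$ is a GOE matrix with off-diagonal variance $1/n$, then $\mu_{M_n}$ satisfies a large deviation principle with speed $n^2$ and rate function $\frac14m_2(\mu)-\frac12\Sigma(\mu)-\frac38$.
\end{theorem}

The Wishart case is in \cite{HP}. Both proofs start from the explicit density of the eigenvalues. Without such a formula, large deviation principles have been obtained for entries with tails heavier than Gaussian \cite{BC}, for sparse matrices \cite{Au}, for eigenvalues of $M_n$ of order $\sqrt n$ \cite{CV}, and for the largest eigenvalue \cite{GH}. Finding the analogue of Theorem \ref{thm:BG} for bounded entries, and in particular for random signs, is a well-known open problem; see \cite{G,GH}. To our knowledge, the exponent at speed $n^2$ for a general smooth linear statistic has not been computed, or shown to exist, for any bounded entry law and any fixed small deviation.

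In the physics literature, diagrammatic arguments predict that at high temperature a matrix model with entries $\pm1$ behaves like the corresponding model on a sphere \cite{CKPR,AHHM}.

\subsection{Main Results}

Let $H(Q|P)$ denote relative entropy, and define
$$ h(s):=\inf\{H(Q|P): Q \text{ has variance } s\}. $$
If $m_1(\mu)=0$ and $0<m_2(\mu)<\infty$, set
\begin{equation}\label{eq:I}
I(\mu):=I_0(\mu)+\tfrac12h(m_2(\mu)),\qquad I_0(\mu):=-\tfrac12\Sigma(\mu)+\tfrac14\log m_2(\mu)-\tfrac18 .
\end{equation}
Otherwise set $I(\mu):=\infty$. The functional $I_0$ is invariant under dilations and does not depend on $P$. It is nonnegative and vanishes at $\musc$. For Gaussian $P$, formula \eqref{eq:I} gives the rate function of Theorem \ref{thm:BG} on centered measures. Finally, let
$$ \Lambda(f):=\sup_\mu\Big\{\int f\,d\mu-I(\mu)\Big\}. $$

\begin{theorem}\label{thm:main}
Let $M_n$ be Wigner matrices satisfying condition {\bf B0} with bound $K$. There is $\eps_0>0$, depending only on $K$, such that for every $f\in\mathcal H_5$ with $\|f\|_5<\eps_0$,
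\begin{equation}\label{eq:main}
\lim_{n\to\infty}\frac1{n^2}\log\E\, e^{nL_n[f]}=\Lambda(f).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:ldp}
Let $M_n$ be Wigner matrices satisfying condition {\bf B0}.
\begin{enumerate}[(i)]
\item Let $f\in\mathcal H_5$, and assume that $f$ does not agree on $[-2,2]$ with a polynomial of degree at most two. There is $y_1>y_0:=\int f\,d\musc$ such that for all $y\in(y_0,y_1)$,
$$ \lim_{n\to\infty}\frac1{n^2}\log\Prob\big(L_n[f]\ge ny\big)=-\inf\Big\{I(\mu):\int f\,d\mu\ge y\Big\}. $$
The same holds for $S_{n,k}[f]$ whenever $k=o(n)$.
\item There is $\eps>0$, depending only on $P$, with the following property. Let $\mu$ be the image of $\musc$ under a map $T$ with $\|T-\mathrm{id}\|_{C^6[-2,2]}\le\eps$, and assume $m_1(\mu)=0$. If $P$ is uniform on $\{-1,1\}$, assume also $m_2(\mu)=1$. Then, with $d$ the bounded Lipschitz distance,
$$ \lim_{\delta\to0}\limsup_{n\to\infty}\Big|\frac1{n^2}\log\Prob\big(d(\mu_{M_n},\mu)<\delta\big)+I(\mu)\Big|=0 . $$
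\end{enumerate}
\end{theorem}

Thus near the semicircle law the large deviations are universal, apart from the cost of changing the second moment. For example, if $\mu$ is as in (ii) for random signs, then the number of labelled graphs on $n$ vertices whose adjacency spectrum, multiplied by $2/\sqrt n$, is close to $\mu$ is
$$ 2^{n^2/2}\exp\Big(\frac{n^2}2\big(\Sigma(\mu)-\Sigma(\musc)\big)+o(n^2)\Big). $$

The next result has no smallness assumption. It determines the whole lower tail of every convex Lipschitz statistic.

\begin{theorem}\label{thm:lc}
Let $M_n$ be Wigner matrices satisfying condition {\bf B1} with parameter $\kappa$. Then \eqref{eq:main} holds for every Lipschitz $f$ such that $f(x)-\kappa x^2/2$ is concave. Moreover, for every convex Lipschitz $\varphi$ and every $y>\varphi(0)$,
$$ \lim_{n\to\infty}\frac1{n^2}\log\Prob\big(L_n[\varphi]\le ny\big)=-\inf\Big\{I(\mu):\int\varphi\,d\mu\le y\Big\}. $$
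\end{theorem}

\begin{remark}
We do not prove a large deviation principle on the space of all probability measures. For atomic $P$, such a principle cannot have rate function $I$, even on a weak neighborhood of $\musc$. Suppose $P$ has an atom of mass $p$. With probability at least $p^{\delta n^2}$, all off-diagonal entries of the first $\lfloor\delta n\rfloor$ rows equal that atom. On this event $\mu_{M_n}$ approaches a measure with an atom of mass $\delta$. This measure has $I=\infty$, and it tends to $\musc$ as $\delta\to0$.

Similarly, \eqref{eq:main} fails for some smooth $f$ when the entries are random signs. Let $0\le f\le1$ be supported within $\eta$ of $\pm1$, with $f(\pm1)=1$. The sign matrices of Paley graphs have all but one of their normalized eigenvalues at $\pm1$, so the upper limit in \eqref{eq:main} is at least $1-\frac12\log2$. But $\int f\,d\mu>\frac1{10}$ forces $I(\mu)\ge c\log(1/\eta)-C$, so $\Lambda(f)\le\frac1{10}$ for small $\eta$.
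\end{remark}

For sample covariance matrices we define, for $\nu$ on $[0,\infty)$ with $0<m_1(\nu)<\infty$,
$$ I_{\mathrm{SC}}(\nu):=-\tfrac12\Sigma(\nu)+\tfrac12\log m_1(\nu)-\tfrac14+h(m_1(\nu)). $$

\begin{theorem}\label{thm:sc}
Let $A_n$ be sample covariance matrices whose entry law is supported in $[-K,K]$. Let $g$ be such that $f(x):=\frac12g(x^2)$ belongs to $\mathcal H_5$. If $\|f\|_5<\eps_0$, then
$$ \lim_{n\to\infty}\frac1{n^2}\log\E\, e^{n\tr g(A_n)}=\sup_\nu\Big\{\int g\,d\nu-I_{\mathrm{SC}}(\nu)\Big\}. $$
Whatever the size of $\|f\|_5$, if $g$ is not affine on $[0,4]$, there is $y_1>y_0:=\int g(x^2)\,d\musc$ such that for all $y\in(y_0,y_1)$,
$$ \lim_{n\to\infty}\frac1{n^2}\log\Prob\big(\tr g(A_n)\ge ny\big)=-\inf\Big\{I_{\mathrm{SC}}(\nu):\int g\,d\nu\ge y\Big\}. $$
\end{theorem}

\subsection{Notation and Overview}

The letters $C,c$ denote positive constants independent of $n$. We write $\|\cdot\|$ and $\|\cdot\|_{\HS}$ for the operator and Hilbert--Schmidt norms, and $W_2$ for the quadratic Wasserstein distance. The divided difference of $\phi$ is $\phi[x,y]:=\frac{\phi(x)-\phi(y)}{x-y}$, with $\phi[x,x]:=\phi'(x)$, and
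$$ D_\mu(\phi):=\iint\phi[x,y]\,d\mu(x)d\mu(y). $$

We study the law of $M_n$ tilted by $e^{nL_n[f]}$. Its entries are dependent, and it is far from the original law, so the usual comparison methods do not apply. For an ordinary Wigner matrix, $\sqrt n\,\phi(M_n)_{12}$ is asymptotically a multiple of $w_{12}$ plus an independent Gaussian variable \cite{PRS}. Our main step is to show that this structure survives the tilt as soon as a Poincar\'e inequality holds. The reason is that, given the rest of the matrix, a few rows interact only through finitely many bilinear forms, and these forms are asymptotically Gaussian. Comparing second moments then produces the Schwinger--Dyson equation of an invariant matrix model (cf.\ \cite{GM}), although there is no rotational invariance and no integration by parts.

Section \ref{sec:wigner} proves Theorems \ref{thm:main}, \ref{thm:ldp} and \ref{thm:lc} from this step, and Section \ref{sec:sc} proves Theorem \ref{thm:sc}. The main step is carried out in Section \ref{sec:key}. The appendices contain the Poincar\'e inequality and the central limit theorem for bilinear forms.

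\section{Proof of Theorems \ref{thm:main}, \ref{thm:ldp} and \ref{thm:lc}}\label{sec:wigner}

By Weyl's inequality, deleting the diagonal of $M_n$ moves each eigenvalue by at most $K/\sqrt n$. We may therefore assume that the diagonal is zero.

We set up both ensembles at once. Let $E$ be the edge set of the complete graph on $n$ vertices ($r=1$) or of the complete bipartite graph on $n+n$ vertices ($r=2$). In the second case the odd vertices form one class, and $f$ is always even. For $w\in[-K,K]^E$, let $M=M(w)$ be the symmetric $rn\times rn$ matrix with entries $w_{ab}/\sqrt n$, where $w_{ab}:=0$ if $ab\notin E$. Put
$$ F(w):=n\tr f(M),\qquad \Lambda_n(f):=\frac1{rn^2}\log\int e^F\,dP^{\otimes E},\qquad d\pi_f\propto e^F\,dP^{\otimes E}. $$

Let $\mathcal R$ be the space of finite sums
\begin{equation}\label{eq:R}
f(x)=\Re\sum_jc_j\log(x-z_j),\qquad \Im z_j>0,\quad c_j\in\C,\quad\sum_jc_j=0 .
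\end{equation}
It is invariant under $x\mapsto-x$. It is dense in $\mathcal H_5$, because its closure contains all translates of the Poisson kernel, whose Fourier transform does not vanish.

We need a Poincar\'e inequality that makes sense for discrete laws. Let $w^{e\to x}$ be $w$ with its coordinate $e$ replaced by $x$. Let $w^{[e]}$ be $w$ or $w^{e\to U}$ according to a fair coin, where $U$ is uniform on $[-K,K]$, and the coin and $U$ are independent of everything else. A law on a cube satisfies $\mathrm{PI}(C)$ if
$$ \var\Phi(w)\le C\sum_e\E|\partial_e\Phi(w^{[e]})|^2 $$
for all smooth $\Phi$. In that case
\begin{equation}\label{eq:PI}
\var\Phi\le C\,\E|\nabla\Phi|_*^2,\qquad |\nabla\Phi|_*^2(w):=\sum_e\sup_{|x|\le K}|\partial_e\Phi(w^{e\to x})|^2 .
\end{equation}

A \emph{section} of $F$ is a function obtained by fixing some of the variables at values in $[-K,K]$. We call $f\in\mathcal R$ \emph{admissible} if there is $C$ such that, for all large $n$, $\mathrm{PI}(C)$ holds for every law proportional to
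\begin{equation}\label{eq:adm}
\exp\big(tF_0+(1-t)(F_1+\dots+F_4)\big)\,dP^{\otimes E'}.
\end{equation}
Here $t\in[0,1]$ and $E'\subset E$. The $F_i$ are sections of $F$ whose variables lie in $E'$, and $F_1,\dots,F_4$ have disjoint sets of variables.

\begin{lemma}\label{lem:PI}
A function $f\in\mathcal R$ is admissible in each of the following cases.
\begin{enumerate}[(i)]
\item $\|f\|_5\le\eps_1$, where $\eps_1>0$ depends only on $K$.
\item $P$ has a density $e^{-V}$ on $[-K,K]$ with $\inf V''>2\sup f''$.
\end{enumerate}
\end{lemma}

\begin{definition}[Critical pair]
Let $f\in C^2$ have bounded first and second derivatives. Let $Q$ be a law with mean $b$ and variance $s>0$, and let $\mu$ be a law with $m_1(\mu)=0$ and $m_2(\mu)\le s$. Put
$$ \lambda:=\frac1s\int xf'(x)\,d\mu(x),\qquad\omega:=\frac1s+2\lambda . $$
The pair $(\mu,Q)$ is critical for $f$ if $dQ\propto e^{\lambda(x-b)^2}dP$ and
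\begin{equation}\label{eq:SD}
D_\mu(\phi)=\cov_\mu(\phi,\ \omega x-2f')
\end{equation}
for every $\phi\in C^1(\R)$ with bounded derivative.
\end{definition}

\begin{theorem}[Limit points of the tilted ensemble]\label{thm:key}
Let $P$ be any nondegenerate law on $[-K,K]$, and let $f\in\mathcal R$ be admissible. Suppose that under $\pi_f$, along a subsequence, $\E\mu_M\to\mu$ and the law of $w_{12}$ tends to $Q$. Then $(\mu,Q)$ is critical for $f$.
\end{theorem}

Theorem \ref{thm:key} is proved in Section \ref{sec:key}, and Lemma \ref{lem:PI} in Appendix \ref{sec:PI}. We now show that critical pairs solve the variational problem. We use convexity along monotone transport, as in \cite{LP}. Write $\mathcal G_f(\nu):=\int f\,d\nu-I(\nu)$ and $\varrho(s):=\frac14\log s+\frac12h(s)$.

\begin{lemma}\label{lem:var}
Let $(\mu,Q)$ be critical for $f$.
\begin{enumerate}[(i)]
\item There are $\eps_2,c>0$, depending only on $K$, such that if $\|f''\|_\infty\le\eps_2$, then $m_2(\mu)\ge\frac12$ and
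\begin{equation}\label{eq:growth}
\mathcal G_f(\nu)\le\mathcal G_f(\mu)-cW_2(\nu,\mu)^2\qquad\text{for all }\nu .
\end{equation}
\item Let $P$ have a density as in {\bf B1} with parameter $\kappa$, not necessarily with variance one. Then $\varrho$ is convex and nondecreasing. If $\kappa>0$, $f''\le\kappa$ and $b=0$, then $\mu$ maximizes $\mathcal G_f$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with some consequences of \eqref{eq:SD} under the assumption $\omega>0$, which we check below in each case. Let $\langle\cdot,\cdot\rangle$ be the inner product of $L^2(\mu)$. Taking $\phi=x$ gives $\langle x,\omega x-2f'\rangle=1$, and hence $m_2(\mu)=s$. Taking $\phi$ increasing and uniformly small with $\phi'(x_0)=1$ shows that $\mu$ has no atom at $x_0$.

Let $S\in L^2(\mu)$ be nondecreasing with mean zero. Truncation, mollification and Fatou's lemma give $D_\mu(S)\le\langle S,\omega x-2f'\rangle$. Since $\log u\le u-1$, the image $S_\#\mu$ satisfies
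\begin{equation}\label{eq:transport}
\Sigma(S_\#\mu)\le\Sigma(\mu)+\langle S-x,\ \omega x-2f'\rangle .
\end{equation}
In particular $\Sigma(\mu)$ is finite. Now let $I(\nu)<\infty$, put $t:=m_2(\nu)\le K^2$, and let $S$ be the nondecreasing map with $S_\#\mu=\nu$. With $W:=W_2(\nu,\mu)=\|S-x\|_{L^2(\mu)}$,
\begin{equation}\label{eq:taylor}
\int f\,d\nu-\int f\,d\mu\le\langle S-x,f'\rangle+\tfrac12W^2\sup f'' .
\end{equation}

(i) We have $|\lambda|s=|\cov_\mu(x,f')|\le\eps_2s$. So for small $\eps_2$ we have $\frac12\le s\le2$ and $\omega\ge\frac14$. If $Q'$ has mean $b'$ and variance $t$, then
$$ H(Q'|P)=H(Q|P)+H(Q'|Q)+\lambda(t-s)+\lambda(b'-b)^2 . $$
By Pinsker's inequality, $H(Q'|Q)\ge c\big((t-s)^2+(b'-b)^2\big)$. Hence, for small $\eps_2$, we have $h(s)=H(Q|P)$ and
\begin{equation}\label{eq:h}
h(t)\ge h(s)+\lambda(t-s)+c(t-s)^2 .
\end{equation}
Write $S=qT$ with $q:=\sqrt{t/s}$, and let $\delta:=\|T-x\|_{L^2(\mu)}$. Then $\langle x-T,x\rangle=\delta^2/2$ and $W^2=q\delta^2+s(q-1)^2$. Applying \eqref{eq:transport} to $T$ and using the dilation invariance of $I_0$, we get
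$$ I_0(\nu)-I_0(\mu)\ge\tfrac\omega4\delta^2+\langle T-x,f'\rangle . $$
Together with \eqref{eq:taylor} and \eqref{eq:h}, this gives
$$ \mathcal G_f(\nu)-\mathcal G_f(\mu)\le(q-1)\langle T,f'\rangle-\tfrac\lambda2(t-s)+\tfrac{\eps_2}2W^2-\tfrac\omega4\delta^2-\tfrac c2(t-s)^2 . $$
Here $\langle T,f'\rangle=\lambda s+O(\eps_2\delta)$, because $T-x$ has mean zero. Also $(q-1)\lambda s-\frac\lambda2(t-s)=-\frac{\lambda s}2(q-1)^2$. So the first three terms add up to $O(\eps_2)(\delta^2+(q-1)^2)$. Since $|t-s|\ge s|q-1|$, inequality \eqref{eq:growth} follows.

(ii) Let $Z(u):=\int e^{ux^2}dP$ and $dQ_u:=e^{ux^2}dP/Z(u)$. If $Q'$ has mean $b'$ and variance $t$, then $H(Q'|P)\ge ut-\log Z(u)$ for every $u\in\R$. For $u\ge0$, apply the entropy inequality to $ux^2$. For $u<0$, apply it to $u(x-b')^2$, and note that $\int e^{u(x-b')^2}dP$ is even and log-concave in $b'$, hence at most $Z(u)$. Equality holds for $Q'=Q_u$, so $h$ is the Legendre transform of $\log Z$.

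Thus at $t=m_2(Q_u)$ we have $h'(t)=u$ and $h''(t)=1/(m_4(Q_u)-t^2)$. Let $\gamma$ be the centered Gaussian law with variance $t$. The logarithm of $dQ_u/d\gamma$ is concave in $x^2$, so it is positive exactly when $x^2$ lies in some interval, with endpoints $\alpha\le\beta$. Therefore $\int(x^2-\alpha)(x^2-\beta)\,d(Q_u-\gamma)\le0$, which says that $m_4(Q_u)\le3t^2$. This proves $\varrho''\ge0$.

Integration by parts gives $1+2ut\ge2\int x^2v'(x^2)\,dQ_u\ge2\kappa t$, that is, $\varrho'\ge\kappa/2$. For the critical pair we have $Q=Q_\lambda$, so $\omega=4\varrho'(s)\ge2\kappa>0$. By \eqref{eq:transport}, \eqref{eq:taylor} and $\langle S-x,x\rangle=\frac12(t-s-W^2)$,
$$ \mathcal G_f(\nu)-\mathcal G_f(\mu)\le\Big(\frac\kappa2-\frac\omega4\Big)W^2+\varrho'(s)(t-s)-\varrho(t)+\varrho(s)\le0 . $$
This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $\eps_0\le\eps_1$ so small that $\|f\|_5<\eps_0$ implies $\|f''\|_\infty\le\eps_2$. Both $\Lambda_n$ and $\Lambda$ are $1$-Lipschitz for the supremum norm, so we may assume that $f\in\mathcal R$. We have
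\begin{equation}\label{eq:integrate}
\Lambda_n(f)=\int_0^1\E_{\pi_{\theta f}}\Big[\int f\,d\mu_M\Big]\,d\theta .
\end{equation}
Since $m_2(\mu_M)\le K^2$, the measures $\E_{\pi_{\theta f}}\mu_M$ are tight. By Lemma \ref{lem:PI}, Theorem \ref{thm:key} and Lemma \ref{lem:var}, each of their limit points maximizes $\mathcal G_{\theta f}$. Every limit point of the integrand in \eqref{eq:integrate} is therefore a subgradient of the convex function $\theta\mapsto\Lambda(\theta f)$. So the integrand converges to the derivative of this function for almost every $\theta$. Since $\Lambda(0)=0$, dominated convergence gives $\Lambda_n(f)\to\Lambda(f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ldp}]
Let $\|f\|_5<\eps_0$, and let $f_j\in\mathcal R$ tend to $f$ in $\mathcal H_5$. By \eqref{eq:growth}, the maximizers of $\mathcal G_{f_j}$ form a Cauchy sequence for $W_2$. The functional $I$ is lower semicontinuous for $W_2$ on $\{m_2\ge\frac12\}$. Hence the limit $\mu_f$ maximizes $\mathcal G_f$ and satisfies \eqref{eq:growth}. It follows that for $g\in\mathcal H_5$,
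\begin{equation}\label{eq:diff}
\Lambda(f+\theta g)=\Lambda(f)+\theta\int g\,d\mu_f+O(\theta^2).
\end{equation}
By Theorem \ref{thm:main}, \eqref{eq:diff} and the exponential Markov inequality, $\mu_M\to\mu_f$ in probability under $\pi_f$. On the event $d(\mu_M,\mu_f)<\delta$, the density of $P^{\otimes E}$ with respect to $\pi_f$ is $\exp\big(-n^2(I(\mu_f)+O(\delta)+o(1))\big)$. Thus
\begin{equation}\label{eq:local}
\frac1{n^2}\log\Prob\big(d(\mu_{M_n},\mu_f)<\delta\big)=-I(\mu_f)+O(\delta)+o(1).
\end{equation}

(i) Let $\theta_1:=\eps_0/(2\|f\|_5)$. The function $\ell(\theta):=\Lambda(\theta f)$ is convex and differentiable on $[0,\theta_1]$, and $\ell'(0)=y_0$. By assumption, there is a polynomial $p$ orthogonal to $1,x,x^2$ in $L^2(\musc)$ with $\int fp\,d\musc>0$. The logarithmic potential of $\musc$ is quadratic on $[-2,2]$, so $I((1+tp)\musc)=O(t^2)$. Hence $\ell(\theta_1)>\theta_1y_0$, and $y_1:=\ell'(\theta_1)>y_0$.

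For $y\in(y_0,y_1)$, choose $\theta$ with $\ell'(\theta)=y$. Then $\int f\,d\mu_{\theta f}=y$ and
$$ \inf\Big\{I(\mu):\int f\,d\mu\ge y\Big\}=I(\mu_{\theta f})=\theta y-\ell(\theta)=\max_{0\le u\le\theta_1}\big(uy-\ell(u)\big). $$
This quantity is continuous in $y$. Markov's inequality gives the upper bound. The lower bound follows by applying \eqref{eq:local} at levels $y'\downarrow y$. The claim for $S_{n,k}[f]$ follows from $|S_{n,k}[f]-L_n[f]|\le k\|f\|_\infty$ and the continuity in $y$.

(ii) By \eqref{eq:local} and Lemma \ref{lem:var}, it is enough to find $Q$, and $f$ with $\|f\|_5=O(\eps)$, such that $(\mu,Q)$ is critical for $f$. Let $s:=m_2(\mu)=1+O(\eps)$.

We first find $\lambda,b=O(\eps)$ such that $dQ\propto e^{\lambda(x-b)^2}dP$ has mean $b$ and variance $s$. For random signs take $\lambda=b=0$. Otherwise, use the inverse function theorem: the Jacobian of $(\lambda,b)\mapsto(m_1(Q)-b,\var_Q(x))$ at the origin is $m_4(P)-1>0$.

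Next let $k(x,y):=1/T[x,y]$, and define $\xi$ on the support of $\mu$ by
$$ \xi(T(x)):=2\,\mathrm{p.v.}\!\int\frac{k(x,y)}{x-y}\,d\musc(y)=xk(x,x)+2\int\frac{k(x,y)-k(x,x)}{x-y}\,d\musc(y). $$
Then $D_\mu(\phi)=\int\phi\,\xi\,d\mu$. In particular $\int\xi\,d\mu=0$ and $\int x\xi\,d\mu=1$. Also $\xi-x$ is $O(\eps)$ in $C^4$. Choose $f$ supported in $[-4,4]$, of size $O(\eps)$ in $C^5$, with $2f'=(s^{-1}+2\lambda)x-\xi$ on the support of $\mu$. Then $\int xf'\,d\mu=\lambda s$, and \eqref{eq:SD} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lc}]
Fix $\delta>0$. Replace $P$ by the law proportional to $e^{-\delta x^2}dP$, which has parameter $\kappa+\delta$. Mollify $f$, multiply it by a cutoff $\chi(x/R)$ with $R$ large, and approximate the result in $\mathcal H_5$. This produces $\tilde f\in\mathcal R$ with
$$ \tilde f''\le\kappa+\delta/2,\qquad|f(x)-\tilde f(x)|\le\delta(1+x^2). $$
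These replacements change $\Lambda_n$ and $\Lambda$ by $O(\delta)$, because all the measures involved have $m_2\le K^2$.

By Lemma \ref{lem:PI}(ii), $\theta\tilde f$ is admissible for $0\le\theta\le1$. Changing the sign of the first row and column preserves $\pi_{\theta\tilde f}$, so every limit point in Theorem \ref{thm:key} has $b=0$. Lemma \ref{lem:var}(ii) and \eqref{eq:integrate} now give $\Lambda_n(\tilde f)\to\Lambda(\tilde f)$ as before. Letting $\delta\to0$ proves \eqref{eq:main}.

For the second claim, let
$$ u_n(y):=-\frac1{n^2}\log\Prob(L_n[\varphi]\le ny),\qquad U(y):=\inf\Big\{I(\mu):\int\varphi\,d\mu\le y\Big\}. $$
Both functions are nonincreasing. The function $u_n$ is convex by Pr\'ekopa's theorem, since $\tr\varphi(M)$ is convex in $w$. The function $U$ is convex because $I=-\frac12\Sigma+\varrho(m_2)-\frac18$ and $\int\varphi\,d\mu$ are convex in the quantile function of $\mu$. Also $U(y)<\infty$ for $y>\varphi(0)$.

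Let $u$ be a subsequential pointwise limit of $u_n$, with values in $[0,\infty]$. Since $\frac1nL_n[\varphi]$ is bounded, Laplace's method and \eqref{eq:main} give, for all $\theta\ge0$,
$$ \sup_y(-\theta y-u(y))=\Lambda(-\theta\varphi)=\sup_y(-\theta y-U(y)). $$
By convex duality, $u=U$ on $(\varphi(0),\infty)$.
\end{proof}

\section{Proof of Theorem \ref{thm:sc}}\label{sec:sc}

Take $r=2$, with the entries of $X_n$ as the edge variables. The eigenvalues of $M$ are $\pm\sqrt{\lambda_i(A_n)}$, so $\tr f(M)=\tr g(A_n)$. The proof of Theorem \ref{thm:main} covers this case and gives
$$ \frac1{n^2}\log\E\, e^{n\tr g(A_n)}\longrightarrow2\Lambda(f). $$
Since $f$ is even, the unique maximizer $\mu_f$ is symmetric. If $\mu$ is symmetric and $\nu$ is its image under $x\mapsto x^2$, then $\Sigma(\nu)=2\Sigma(\mu)$ and $m_1(\nu)=m_2(\mu)$. Hence $I_{\mathrm{SC}}(\nu)=2I(\mu)$, which proves the first claim.

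If $g$ is not affine on $[0,4]$, then $f$ is not a polynomial of degree at most two on $[-2,2]$. The second claim now follows from the proof of Theorem \ref{thm:ldp}(i). Even test functions suffice in \eqref{eq:diff}, because $\mu_M$ is symmetric. \qed

\section{Proof of Theorem \ref{thm:key}}\label{sec:key}

We use the following central limit theorem, proved in Appendix \ref{sec:clt}. For log-concave vectors, statements of this type are studied in \cite{JLV}. From now on $\langle\cdot,\cdot\rangle$ is the standard bilinear form.

\begin{lemma}\label{lem:clt}
Let $x_1,\dots,x_4$ be independent random vectors in $[-K,K]^m$, $m\le2n$, each satisfying $\mathrm{PI}(C)$, and let $\tilde x_a:=x_a-\E x_a$. Let $B_{ab}$ be real matrices of norm at most $C$, and put $Z_{ab}:=n^{-1/2}\langle\tilde x_a,B_{ab}\tilde x_b\rangle$. Then
$$ \E\exp\Big(i\sum_{a<b}Z_{ab}\Big)=\exp\Big(-\frac12\sum_{a<b}\E Z_{ab}^2\Big)+O(n^{-1/2}). $$
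\end{lemma}

Write $f$ as in \eqref{eq:R}. Fix any $z$ with $\Im z>0$, and add $z$ and $-\bar z$ to the list $(z_j)$ with coefficients zero. Constants may depend on this list and on $f$. Let
$$ \eta:=\min_j\Im z_j,\qquad G(z_j):=(M-z_j)^{-1},\qquad\mathsf m_j:=\int\frac{d\mu(x)}{x-z_j}, $$
and let $g_{ab}:=(\sqrt n\,G_{ab}(z_j))_j$. We often omit the argument $z_j$. Unless stated otherwise, expectations refer to $\pi_f$, which is invariant under automorphisms of the graph. Since $\tr M=0$ and $m_2(\mu_M)\le K^2$, we have $m_1(\mu)=0$ and $m_2(\mu)\le K^2$.

\subsection*{Step 1: resolvent entries}
By symmetry and $\sum_b|G_{ab}|^2\le\eta^{-2}$,
\begin{equation}\label{eq:ward}
\E|g_{ab}|^2\le C\qquad(a\ne b).
\end{equation}
For $e=uv$ we have $\partial_eG_{ab}=-(G_{au}G_{vb}+G_{av}G_{ub})/\sqrt n$. Put $p_u:=|G_{au}|+|G_{bu}|$, so that $\sum_up_u^2\le C$. By the resolvent identity, changing $w_e$ changes $p_u$ and $p_v$ by $O(n^{-1/2})(p_u+p_v)$. Hence
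$$ \sqrt n\sup_x|\partial_eG_{ab}(w^{e\to x})|\le Cp_up_v+Cn^{-1/2}(p_u^2+p_v^2), $$
and therefore $|\nabla G_{ab}|_*^2\le C/n$ for all $a,b$. By \eqref{eq:PI}, $\var G_{aa}\le C/n$ and $\var|g_{12}|^2\le C\E(1+|g_{12}|^2)$. Thus
\begin{equation}\label{eq:diag}
G_{aa}(z_j)\to\mathsf m_j\ \text{ in }L^2,\qquad\E|g_{12}|^4\le C .
\end{equation}
Passing to a further subsequence, we assume that $(w_{12},g_{12})$ converges in distribution to a law $\Theta$.

Let $\Phi$ be real, smooth and compactly supported. Put $\Phi_e:=\Phi(w_e,g_e)$ and $\Psi:=|E|^{-1}\sum_e\Phi_e$. The map $w\mapsto\sqrt nG$ is $C$-Lipschitz from the Euclidean norm to the Hilbert--Schmidt norm, and $\|\partial_e^2\sqrt nG\|_{\HS}\le C/\sqrt n$. So $|\nabla\Psi|\le C/n$ and $|\partial_e^2\Psi|\le Cn^{-3/2}$ everywhere on the cube. This gives $|\nabla\Psi|_*^2\le C/n$. By \eqref{eq:PI} and symmetry,
\begin{equation}\label{eq:uncond}
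\cov(\Phi_{12},\Phi_{34})=\var\Psi+O(1/n)\longrightarrow0 .
\end{equation}

\subsection*{Step 2: decoupling four rows}
Let $N$ be the minor of $M$ obtained by deleting the vertices $1,\dots,4$, and let $R:=(N-z_j)^{-1}$. For $a,b\le4$ put $x_a:=(w_{au})_{u>4}$ and
$$ \zeta_{ab}:=\frac{\langle x_a,Rx_b\rangle}{\sqrt n},\qquad S_{ab}:=-z_j\delta_{ab}+\frac{w_{ab}-\zeta_{ab}}{\sqrt n}. $$
The Schur complement $S$ is the inverse of the upper left $4\times4$ block of $G$. It belongs to the compact convex set
$$ \mathcal S:=\{S=S^{\mathrm T}:\ \Im S\le-\eta,\ \|S\|\le C\}. $$
Write $S=S^d+S^o$ for its diagonal and off-diagonal parts. Then $S^d\in\mathcal S$ as well. By Schur's determinant formula and continuity of the branches, $\tr\log(M-z_j)=\tr\log(N-z_j)+\tr\log S$. Consequently, for fixed $N$,
$$ F=\text{const}+\sum_{a=1}^4F_a(x_a)+\Delta,\qquad\Delta:=n\Re\sum_jc_j\big(\tr\log S-\tr\log S^d\big)(z_j). $$
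Here $F_a$ is the section of $F$ in which all entries outside $N$ and $x_a$ are zero.

The function $\tr\log S-\tr\log S^d$ is smooth near $\mathcal S$. It vanishes together with its gradient when $S^o=0$. With $Y:=1+n\sum_j\|S^o(z_j)\|_{\HS}^2$, Taylor's formula gives $|\Delta|\le CY$ and
\begin{equation}\label{eq:Delta}
\Delta=-\sum_{a<b}\Re\sum_jc_j\frac{(w_{ab}-\zeta_{ab})^2}{S_{aa}S_{bb}}(z_j)+O(n^{-1/2}Y^{3/2}).
\end{equation}
Since $|Rx_a|^2\le Cn$, we have $|\nabla S_{ab}|_*^2\le C/n$, where gradients are now taken with $N$ fixed. It follows that
\begin{equation}\label{eq:gradY}
|\nabla Y|_*^2+|\nabla\Delta|_*^2\le CY .
\end{equation}

For $t\in[0,1]$, let $\pi^N_t$ be the law of the entries in the first four rows with density proportional to $\exp(\sum_aF_a+t\Delta)$ with respect to the product measure. Write $\E_t$ for its expectation. This law has the form \eqref{eq:adm}, so it satisfies $\mathrm{PI}(C)$. The law $\pi_1^N$ is $\pi_f$ conditioned on $N$. Under $\pi_0^N$, the vectors $x_a$ and the variables $w_{ab}$, $a<b\le4$, are all independent.

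By \eqref{eq:PI} and \eqref{eq:gradY}, $|\partial_t\E_tY|=|\cov_t(Y,\Delta)|\le C\E_tY$. Gr\"onwall's inequality gives
\begin{equation}\label{eq:gronwall}
\E_0Y\le C\,\E_1Y .
\end{equation}
By Cramer's rule, each off-diagonal entry of $S$ is at most $C\max_{a<b\le4}|G_{ab}|$ in modulus. So \eqref{eq:ward} yields
\begin{equation}\label{eq:EY}
\E[\E_1Y]\le C .
\end{equation}

\subsection*{Step 3: the conditional limit}
Fix a deterministic sequence of minors $N=N_n$ along which $\E_1Y$ is bounded. By \eqref{eq:gronwall}, $\E_0Y$ is bounded too, and so are the means $\E_0\zeta_{ab}$ for $a<b$.

Let $\bar x_a:=\E_0x_a$. The vectors $x_1$ and $x_3$ have the same law, so
$$ (\Im z_j)\,|R\bar x_1|^2=\Im\langle\bar x_1,R\bar x_1\rangle=\sqrt n\,\Im\E_0\zeta_{13}=O(\sqrt n). $$
The same holds for $\bar x_2=\bar x_4$. The covariance matrices of the $x_a$ have bounded norm by \eqref{eq:PI}. Hence, in $L^2(\pi_0^N)$,
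$$ \zeta_{ab}=\E_0\zeta_{ab}+n^{-1/2}\langle x_a-\bar x_a,R(x_b-\bar x_b)\rangle+O(n^{-1/4})\qquad(a<b). $$
We apply Lemma \ref{lem:clt}, taking for $B_{ab}$ real linear combinations of the matrices $\Re R(z_j)$ and $\Im R(z_j)$. Along a subsequence, the six vectors $(\zeta_{ab}(z_j))_j$ converge under $\pi_0^N$ to independent, possibly degenerate, Gaussian vectors with laws $\gamma_{ab}$. Since $\var_0S_{aa}\le C/n$, we may also assume that $S_{aa}(z_j)$ converges in probability to a constant $\varsigma_{aj}\ne0$.

Now $d\pi_1^N=e^\Delta d\pi_0^N/\E_0e^\Delta$, and $\Delta$ is tight under both measures. So $\E_0e^\Delta$ is bounded away from $0$ and $\infty$, and we may assume that it converges. Test against compactly supported continuous functions, use \eqref{eq:Delta}, and recall that $Y$ is tight under $\pi_1^N$. We find that under $\pi_1^N$ the six pairs $(w_{ab},\zeta_{ab})$ converge to \emph{independent} limits. For an edge $ab$, the limit has law proportional to
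\begin{equation}\label{eq:limit}
\exp\Big(-\Re\sum_jc_j\frac{(w-\zeta_j)^2}{\varsigma_{aj}\varsigma_{bj}}\Big)\,dP(w)\,d\gamma_{ab}(\zeta).
\end{equation}
In particular, this measure is finite. Inverting $S$, we also have, in probability under $\pi_1^N$,
\begin{equation}\label{eq:invert}
G_{aa}(z_j)\to\frac1{\varsigma_{aj}},\qquad\sqrt n\,G_{ab}(z_j)-\frac{\zeta_{ab}(z_j)-w_{ab}}{\varsigma_{aj}\varsigma_{bj}}\to0 .
\end{equation}

\subsection*{Step 4: removing the conditioning}
Step 3 applies to every sequence of minors with $\E_1Y$ bounded. So $\cov(\Phi_{12},\Phi_{34}\mid N)\to0$ uniformly on $\{\E_1Y\le C'\}$ for each $C'$, and hence in $L^1$ by \eqref{eq:EY}. Since $\E[\Phi_{12}\mid N]=\E[\Phi_{34}\mid N]$, we get from \eqref{eq:uncond}
$$ \var\E[\Phi_{12}\mid N]=\cov(\Phi_{12},\Phi_{34})-\E\cov(\Phi_{12},\Phi_{34}\mid N)\longrightarrow0 . $$
Thus the conditional law of $(w_{12},g_{12})$ given $N$ converges to $\Theta$ in probability.

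By this, \eqref{eq:diag} and \eqref{eq:EY}, we can choose minors $N_n$ along which $\E_1Y$ is bounded, the conditional law tends to $\Theta$, and $\E_1|G_{aa}(z_j)-\mathsf m_j|\to0$. For this sequence $\varsigma_{aj}=1/\mathsf m_j$, and \eqref{eq:limit} and \eqref{eq:invert} describe $\Theta$.

\subsection*{Step 5: the equations}
Let $\mathcal V$ be the space of functions $\phi(x)=\Re\sum_j\alpha_j/(x-z_j)$ with $\alpha_j\in\C$. When $r=2$, keep only the odd ones. Note that $f'\in\mathcal V$ and $D_\mu(\phi)=-\Re\sum_j\alpha_j\mathsf m_j^2$. By \eqref{eq:invert}, the limit of $\sqrt n\,\phi(M)_{12}$ is
$$ g_\phi=\zeta_\phi+wD_\mu(\phi),\qquad\zeta_\phi:=\Re\sum_j\alpha_j\mathsf m_j^2\zeta_j . $$
Expanding the square in \eqref{eq:limit}, we see that $(w,\zeta)$ has law proportional to
$$ \exp\big(2w\zeta_{f'}+w^2D_\mu(f')\big)\,dP(w)\,d\gamma(\zeta), $$
where $\gamma$ is $\gamma_{12}$ times the exponential of a quadratic form. The total mass is finite, so after normalization $\gamma$ is a Gaussian law.

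Let $\mathsf a(\phi)$ and $\Gamma(\phi,\psi)$ be the mean and covariance of the variables $\zeta_\phi$ under $\gamma$, and put
\begin{equation}\label{eq:slope}
\ell(\phi):=D_\mu(\phi)+2\Gamma(\phi,f').
\end{equation}
Integrating out $\zeta$ shows that
\begin{equation}\label{eq:Q}
dQ\propto\exp\big(2\mathsf a(f')w+\ell(f')w^2\big)\,dP .
\end{equation}
In particular $Q$ has variance $s>0$; let $b$ be its mean. Given $w$, the variables $g_\phi$ have means $\mathsf a(\phi)+w\ell(\phi)$ and covariance $\Gamma$.

On the other hand, the first two moments can be read off from the spectrum:
\begin{equation}\label{eq:moments}
\E g_\phi=0,\qquad\E[wg_\phi]=\cov_\mu(x,\phi),\qquad\E[g_\phi g_\psi]=\cov_\mu(\phi,\psi).
\end{equation}
The first identity holds because $|\sum_{ab\in E}\phi(M)_{ab}|\le Cn$. The other two follow by expanding $(M\phi(M))_{11}$ and $(\phi(M)\psi(M))_{11}$, and using symmetry and \eqref{eq:diag}. When $r=2$, we use that $\phi(M)$ is supported on $E$ for odd $\phi$.

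Comparing the two descriptions gives
$$ \mathsf a(\phi)=-b\ell(\phi),\qquad s\ell(\phi)=\cov_\mu(x,\phi),\qquad\Gamma(\phi,\psi)=\cov_\mu(\phi,\psi)-s\ell(\phi)\ell(\psi). $$
Thus $\ell(f')=\lambda$, and \eqref{eq:Q} becomes $dQ\propto e^{\lambda(w-b)^2}dP$. Substituting into \eqref{eq:slope},
$$ D_\mu(\phi)=(1+2\lambda s)\ell(\phi)-2\cov_\mu(\phi,f')=\cov_\mu(\phi,\ \omega x-2f'). $$
When $r=2$, this identity also holds for even $\phi$, since both sides vanish by the symmetry of $\mu$.

The point $z$ was arbitrary, and $\mu$, $Q$ and $\omega$ do not depend on it. So \eqref{eq:SD} holds on a dense subspace of $\mathcal H_5$, and hence on $\mathcal H_5$. By cutoff and mollification it holds for all $\phi\in C^1$ with bounded derivative.

Finally, $\Gamma(\phi,\phi)\ge0$ gives $\cov_\mu(x,\phi)^2\le s\var_\mu(\phi)$. Taking $\phi=\Re\frac{y^2}{x-iy}$ and letting $y\to\infty$ yields $m_2(\mu)\le s$. The pair $(\mu,Q)$ is therefore critical. \qed

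\appendix

\section{Proof of Lemma \ref{lem:PI}}\label{sec:PI}

The Hessian of $F$ is at most $2\sup f''$ times the identity, and the same is true of the exponent in \eqref{eq:adm}. In case (ii) these laws are therefore uniformly log-concave, and the claim follows from the Brascamp--Lieb inequality \cite{BL}.

For case (i) we use the discrete Bochner method of \cite{BCDP}. Related criteria, in terms of the operator norm of the interaction, appear in \cite{BB,AJKPV}. Define
$$ [F]:=\sum_{k,l\ge1}\frac{(2K)^{k+l}}{k!\,l!}\sup_{w}\Big\|\big(\partial_e^k\partial_{e'}^lF(w)\big)_{e,e'}\Big\| . $$

\begin{lemma}\label{lem:bochner}
There is an absolute constant $c_0>0$ with the following property. Suppose that $F$ is given on the cube by its Taylor series in any two variables about any point, and that $[F]\le c_0$. Then the law $d\pi\propto e^FdP^{\otimes E}$ satisfies $\mathrm{PI}(C)$, with $C$ depending only on $K$.
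\end{lemma}

\begin{proof}
Let $\pi_e$ be the conditional law of $w_e$ given the other variables. Let $\mathsf D_e\Phi:=\Phi-\pi_e\Phi$, which is an orthogonal projection in $L^2(\pi)$, and let $\mathsf L:=\sum_e\mathsf D_e$. The kernel of $\mathsf L$ consists of the constants. It is enough to prove $\mathsf L^2\ge\frac12\mathsf L$, since then
$$ \var\Phi\le2\sum_e\E(\mathsf D_e\Phi)^2\le4K\sum_e\E\int_{-K}^K|\partial_e\Phi(w^{e\to x})|^2dx . $$

Put $u_e(x'):=\Phi(w)-\Phi(w^{e\to x'})$, so that $\mathsf D_e\Phi=\int u_e\,d\pi_e$. Fix $e\ne e'$ and condition on all other variables. Let $k(x,y)$ be the density of $(x,y)=(w_e,w_{e'})$ with respect to the product $p\otimes q$ of its marginals. Draw $x'$ from $\pi_e$ and $y'$ from $\pi_{e'}$. The law of $(x,x',y,y')$ has density $k(x,y)k(x',y)k(x,y')$ with respect to $p^{\otimes2}\otimes q^{\otimes2}$.

After multiplication by $k(x',y')$, this measure is invariant under $x\leftrightarrow x'$ and under $y\leftrightarrow y'$. By symmetrization, the integral of $u_eu_{e'}$ against it equals the integral of
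$$ \tfrac14\big(\Phi(x,y)-\Phi(x',y)-\Phi(x,y')+\Phi(x',y')\big)^2\ge0 . $$
Consequently
\begin{equation}\label{eq:bochner}
\E[\mathsf D_e\Phi\,\mathsf D_{e'}\Phi]\ge-\E\iint\big(k(x',y')-1\big)u_e(x')u_{e'}(y')\,d\pi_e(x')\,d\pi_{e'}(y').
\end{equation}

Now fix $w$. The conditional law of the two variables is proportional to $e^{J}d\pi_e\,d\pi_{e'}$, where
$$ J=J_{ee'}(x',y'):=\sum_{k,l\ge1}\frac{(x'-w_e)^k(y'-w_{e'})^l}{k!\,l!}\,\partial_e^k\partial_{e'}^lF(w). $$
The Euclidean norm of a row of a matrix is at most its operator norm, so $\sum_{e'}\|J_{ee'}\|_\infty^2\le[F]^2$. Moreover,
$$ k=\frac{e^J\,\pi_e\pi_{e'}(e^J)}{\pi_e(e^J)\,\pi_{e'}(e^J)}=1+(1-\pi_e)(1-\pi_{e'})J+O(\|J\|_\infty^2). $$
Insert this in \eqref{eq:bochner} and sum over $e\ne e'$. Write $\|u_e\|$ for the norm in $L^2(\pi_e)$. Before taking the expectation, the linear term is
$$ \sum_{k,l\ge1}\frac1{k!\,l!}\sum_{e\ne e'}\alpha_{e,k}\,\alpha_{e',l}\,\partial_e^k\partial_{e'}^lF,\qquad\alpha_{e,k}:=\cov_{\pi_e}\big(u_e,(x'-w_e)^k\big). $$
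We have $|\alpha_{e,k}|\le(2K)^k\|u_e\|$, and deleting the diagonal of a matrix at most doubles its norm. So this term is at most $2[F]\sum_e\|u_e\|^2$. By Schur's test, the quadratic term is at most $C[F]^2\sum_e\|u_e\|^2$. Since $\E\|u_e\|^2=2\E(\mathsf D_e\Phi)^2$, we conclude that $\mathsf L^2\ge(1-C[F])\mathsf L$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:PI}(i)]
For $e=ab$, let $B_e$ be the matrix with ones at $(a,b)$ and $(b,a)$ and zeros elsewhere. Let $\Pi_e:=B_e^2$, the projection onto the coordinates $a,b$. Let $m=k+l$. By Duhamel's formula, $\partial_e^k\partial_{e'}^l\,n\tr e^{itM}$ equals $n(it/\sqrt n)^m$ times an average of terms
$$ \tr(B_1U_1B_2U_2\cdots B_mU_m). $$
Here $k$ of the $B_i$ equal $B_e$ and $l$ of them equal $B_{e'}$. The $U_i$ are unitary, and neither they nor the averaging measure depend on $e,e'$. We bound the norm of each such term as a matrix indexed by $(e,e')$.
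\begin{enumerate}[(a)]
\item If $m=2$, the norm is at most $2$, because $\|\sum_e\alpha_eB_e\|_{\HS}^2=2|\alpha|^2$.
\item If $m=3$, the two equal factors are cyclically adjacent. Every vertex has degree at most $n$, so $\|\sum_e\alpha_eB_eUB_e\|_{\HS}^2\le(2+2n)|\alpha|^2$. The norm is thus at most $\sqrt{8n}$.
\item If $m\ge4$, the cyclic word passes from $B_e$ to $B_{e'}$ and back. So the entry is at most $\|\Pi_eU\Pi_{e'}\|_{\HS}\|\Pi_{e'}U'\Pi_e\|_{\HS}$ in modulus, where $U,U'$ are two of the $U_i$. Since $\sum_{e'}\|\Pi_eU\Pi_{e'}\|_{\HS}^2\le2n$, Schur's test bounds the norm by $2n$.
\end{enumerate}
By Fourier inversion,
$$ [F]\le C_K\int(t^2+t^4)\,e^{4K|t|/\sqrt n}\,|\hat f(t)|\,dt . $$
For $f\in\mathcal R$, the transform $\hat f$ decays exponentially. So for large $n$ the Taylor series converge to $F$, and $[F]\le C_K\|f\|_5$. Passing to a section does not increase $[F]$, so the exponent $\tilde F$ in \eqref{eq:adm} satisfies $[\tilde F]\le4[F]$. Lemma \ref{lem:bochner} finishes the proof.
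\end{proof}

\section{Proof of Lemma \ref{lem:clt}}\label{sec:clt}

By \eqref{eq:PI}, for every vector $v$ and every matrix $A$,
\begin{equation}\label{eq:quad}
\E\langle v,\tilde x_a\rangle^2\le C|v|^2,\qquad\var\langle\tilde x_a,A\tilde x_a\rangle\le C\|A\|_{\HS}^2,\qquad\E\langle v,\tilde x_a\rangle^4\le C|v|^4 .
\end{equation}

We first construct a Stein kernel, following the idea of \cite{CFP}. By $\mathrm{PI}(C)$, the quantity $\E[\langle v,\tilde x_1\rangle\Phi(x_1)]$ is a linear functional of the vector $(\partial_i\Phi(x_1^{[i]}))_i\in L^2$, of norm at most $C|v|$. Represent it by an element of the closed span of such vectors. This element depends linearly on $v$. We obtain a random matrix $\tau$, depending only on $x_1$ and the auxiliary variables, with
\begin{equation}\label{eq:stein}
\E[\langle v,\tilde x_1\rangle\Phi(x_1)]=\E\sum_i(\tau v)_i\,\partial_i\Phi(x_1^{[i]}),\qquad\E|\tau v|^2\le C|v|^2 .
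\end{equation}
In particular $\E\|\tau\|_{\HS}^2\le Cn$, and $\E\tau$ is the covariance matrix of $x_1$.

Let $Z:=\sum_{a<b}Z_{ab}$, $u_b:=n^{-1/2}B_{1b}\tilde x_b$ and $y:=u_2+u_3+u_4$, so that $y$ is the gradient of $Z$ in $x_1$. Let $0\le t\le1$. We apply \eqref{eq:stein} with $v=u_2$, conditionally on $x_2,x_3,x_4$:
$$ \E[Z_{12}e^{itZ}]=it\,\E\big[\langle\tau u_2,y\rangle e^{itZ}\big]+O\Big(\E\sum_j|(\tau u_2)_j|\,y_j^2\Big). $$
The error is $O(n^{-1/2})$, because $\E|\tau u_2|^2\le C$ and $\E y_j^4\le Cn^{-2}$.

Given $\tau$, the variable $\langle\tau u_2,y\rangle$ has mean $\vartheta:=\tr(\tau\cov u_2)$. By \eqref{eq:quad}, its conditional variance is at most $Cn^{-2}\|\tau\|_{\HS}^2$. Therefore
$$ \E[Z_{12}e^{itZ}]=it\,\E[\vartheta\,\psi(x_1)]+O(n^{-1/2}),\qquad\psi(x_1):=\E[e^{itZ}\mid x_1]. $$
We have $\E\vartheta=\E Z_{12}^2$ and $\E\vartheta^2\le C$.

It remains to see that $\psi$ is nearly constant. Since $\|\cov y\|\le C/n$, we have everywhere
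$$ |\nabla\psi|^2=t^2\big|\E[ye^{itZ}\mid x_1]\big|^2\le C/n,\qquad|\partial_j^2\psi|\le\E y_j^2\le C/n . $$
Hence $|\nabla\psi|_*^2\le C/n$, and $\var\psi\le C/n$ by \eqref{eq:PI}. We conclude that
$$ \E[Z_{12}e^{itZ}]=it\,\E[Z_{12}^2]\,\E e^{itZ}+O(n^{-1/2}). $$
The same holds for each pair $a<b$. Summing over the pairs,
$$ \frac d{dt}\E e^{itZ}=-t\Big(\sum_{a<b}\E Z_{ab}^2\Big)\E e^{itZ}+O(n^{-1/2}). $$
Solving this equation on $[0,1]$ proves the lemma. \qed

\begin{thebibliography}{99}

\bibitem{AJKPV} N. Anari, V. Jain, F. Koehler, H. T. Pham, T.-D. Vuong, \emph{Universality of spectral independence with applications to fast mixing in spin glasses}, Proceedings of SODA 2024.

\bibitem{AHHM} D. Anninos, S. A. Hartnoll, L. Huijse, V. L. Martin, \emph{Large $N$ matrices from a nonlocal spin system}, Classical Quantum Gravity 32 (2015).

\bibitem{Au} F. Augeri, \emph{Large deviations of the empirical spectral measure of supercritical sparse Wigner matrices}, Adv. Math. (2025).

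\bibitem{BB} R. Bauerschmidt, T. Bodineau, \emph{A very simple proof of the LSI for high temperature spin systems}, J. Funct. Anal. 276 (2019).

\bibitem{BG} G. Ben Arous, A. Guionnet, \emph{Large deviations for Wigner's law and Voiculescu's non-commutative entropy}, Probab. Theory Related Fields 108 (1997).

\bibitem{BC} C. Bordenave, P. Caputo, \emph{A large deviation principle for Wigner matrices without Gaussian tails}, Ann. Probab. 42 (2014).

\bibitem{BCDP} A.-S. Boudou, P. Caputo, P. Dai Pra, G. Posta, \emph{Spectral gap estimates for interacting particle systems via a Bochner-type identity}, J. Funct. Anal. 232 (2006).

\bibitem{BLZ} P. Bourgade, P. Lopatto, O. Zeitouni, \emph{Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices}, arXiv:2312.13335.

\bibitem{BL} H. J. Brascamp, E. H. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. 22 (1976).

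\bibitem{CV} S. Chatterjee, S. R. S. Varadhan, \emph{Large deviations for random matrices}, Commun. Stoch. Anal. 6 (2012).

\bibitem{CFP} T. Courtade, M. Fathi, A. Pananjady, \emph{Existence of Stein kernels under a spectral gap, and discrepancy bounds}, Ann. Inst. Henri Poincar\'e Probab. Stat. 55 (2019).

\bibitem{CKPR} L. F. Cugliandolo, J. Kurchan, G. Parisi, F. Ritort, \emph{Matrix models as solvable glass models}, Phys. Rev. Lett. 74 (1995).

\bibitem{G} A. Guionnet, \emph{Rare events in random matrix theory}, Proceedings of the International Congress of Mathematicians 2022.

\bibitem{GH} A. Guionnet, J. Husson, \emph{Large deviations for the largest eigenvalue of Rademacher matrices}, Ann. Probab. 48 (2020).

\bibitem{GM} A. Guionnet, E. Maurel-Segala, \emph{Combinatorial aspects of matrix models}, ALEA 1 (2006).

\bibitem{GZ} A. Guionnet, O. Zeitouni, \emph{Concentration of the spectral measure for large matrices}, Electron. Commun. Probab. 5 (2000).

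\bibitem{HP} F. Hiai, D. Petz, \emph{Eigenvalue density of the Wishart matrix and large deviations}, Infin. Dimens. Anal. Quantum Probab. Relat. Top. 1 (1998).

\bibitem{JLV} H. Jiang, Y. T. Lee, S. Vempala, \emph{A generalized central limit conjecture for convex bodies}, Geometric Aspects of Functional Analysis, Springer, 2020.

\bibitem{LS} B. Landon, P. Sosoe, \emph{Almost-optimal bulk regularity conditions in the CLT for Wigner matrices}, arXiv:2204.03419.

\bibitem{LP} M. Ledoux, I. Popescu, \emph{Mass transportation proofs of free functional inequalities, and free Poincar\'e inequalities}, J. Funct. Anal. 257 (2009).

\bibitem{OS} S. O'Rourke, A. Soshnikov, \emph{Partial linear eigenvalue statistics for Wigner and sample covariance random matrices}, J. Theoret. Probab. 28 (2015).

\bibitem{PRS} A. Pizzo, D. Renfrew, A. Soshnikov, \emph{Fluctuations of matrix entries of regular functions of Wigner matrices}, J. Stat. Phys. 146 (2012).

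\bibitem{S} M. Shcherbina, \emph{Central limit theorem for linear eigenvalue statistics of the Wigner and sample covariance random matrices}, arXiv:1101.3249.

\bibitem{SW} P. Sosoe, P. Wong, \emph{Regularity conditions in the CLT for linear eigenvalue statistics of Wigner matrices}, arXiv:1210.5666.

\end{thebibliography}

\end{document}
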